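# A SIMPLE PARALLEL ALGORITHM TO APPROXIMATE THE PERMANENT WITHIN A FACTOR $1+\epsilon$

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that the permanent of any $n\times n$ non-negative matrix can be approximated within relative error $\epsilon$ by a randomized algorithm that uses polynomially many processors and runs in time $\sqrt n$, up to polylogarithmic factors. The time drops to $O(\ln^2(n/\epsilon))$ whenever the near-perfect matchings outweigh the perfect ones by at most a polynomial factor, as they do for dense 0-1 matrices. We also sample perfect matchings of planar bipartite graphs in polylogarithmic time. The algorithms run no Markov chain. They combine independent random matchings in pairs, along a binary tree of logarithmic height.

## 1. INTRODUCTION

Barvinok [3] showed that a single random determinant approximates the permanent of a non-negative matrix within a factor $2^{O(n)}$. He noted that this algorithm parallelizes, and asked how much better one can do in polynomial time. Any relative error is now attainable [15], but by long sequential simulations of Markov chains. In this paper we attain any relative error in parallel: in sublinear time for all matrices, and in polylogarithmic time for the whole class treated by Jerrum and Sinclair [14].

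**(1.1) Permanent.** For an $n\times n$ matrix $A=(a_{uv})$, let
$$\operatorname{per}A=\sum_{\sigma\in S_n}\prod_{u=1}^n a_{u\sigma(u)}.$$
Following a proposal of Broder [4], Jerrum and Sinclair [14] gave a randomized approximation scheme for dense 0-1 matrices and, more generally, for matrices with a polynomial ratio $\kappa$ (defined below). Jerrum, Sinclair and Vigoda [15] treated all non-negative matrices. The fastest scheme we know of takes $\widetilde O(n^3\epsilon^{-2})$ steps [6]. Schemes for general graphs [21] and for mixed discriminants [7] are recent. So are deterministic approximations within $(1+\epsilon)^n$ and $e^{o(n)}$ [8], [17].

Much less is known about parallel time. A perfect matching can be *found* in RNC, that is, in randomized polylogarithmic time with polynomially many processors. Mulmuley, Vazirani and Vazirani [20] asked whether it can also be *sampled* in this way. Teng [24] showed that simulating the known sequential procedures is P-complete, and took this as negative evidence. RNC algorithms are known for counting all matchings when degrees and weights are bounded ([11], see also [19]). That regime does not reach perfect matchings: already on a cycle, weights of order $n^2$ are needed. Even for planar graphs, where exact counting is in NC, the known samplers take time a power of $n$ [1], [2].

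**(1.2) Matchings.** Let $G$ be a graph with $2n\ge4$ vertices and positive edge weights $a_e$. For a matching $M$ and $\lambda>0$, let
$$a(M)=\prod_{e\in M}a_e,\qquad Z_\lambda(G)=\sum_M\lambda^{|M|}a(M),\qquad \pi_\lambda(M)=\frac{\lambda^{|M|}a(M)}{Z_\lambda(G)}.$$
We write $Z=Z_1$. A vertex not covered by $M$ is *free*. Let $\operatorname{pm}G$ be the total weight of the perfect matchings. Let $\kappa(G)$ be the total weight of the matchings with $n-1$ edges, divided by $\operatorname{pm}G$. A *random perfect matching* is one chosen with probability proportional to its weight.

We identify a matrix $A$ with the weighted bipartite graph on its rows and columns, so that $\operatorname{pm}A=\operatorname{per}A$.

By the Heilmann–Lieb theorem [12], all roots of the polynomial $\lambda\mapsto Z_\lambda(G)$ are real and negative. If $\operatorname{pm}G>0$, we therefore have $Z_\lambda(G)=\operatorname{pm}G\cdot\prod_{i=1}^n(\lambda+\theta_i)$ with $\theta_i>0$ and $\sum\theta_i=\kappa(G)$. Hence
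$$\pi_\lambda\{M\text{ is perfect}\}\ \ge\ e^{-\kappa(G)/\lambda}.\tag{1.2.1}$$

Section 2 gives the basic algorithm and the results. Section 3 proves an entropy inequality on which everything rests. Section 4 shows how to rescale an arbitrary matrix, and Section 5 completes the proofs. Section 6 treats bit complexity and applications.

## 2. MAIN RESULTS

"Time" means time on a parallel random access machine. For now, arithmetic operations on reals and tosses of a coin with a given bias have unit cost (see Section 6.1). Distances between distributions are in total variation, and $0<\epsilon<1$.

Let $X$ and $Y$ be matchings. Each component of the multigraph $X+Y$ is an isolated vertex, a doubled edge, an alternating cycle or an alternating path. To *switch* a component is to move its $X$-edges to $Y$ and its $Y$-edges to $X$. A component is *augmenting* if it has more edges in $X$ than in $Y$. It then has exactly one more.

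Fix $\delta=10^{-4}$. To **cross** $X$ with $Y$, switch each augmenting component independently with probability $\delta$. We denote the resulting pair by $(X^*,Y^*)$ and call $Y^*$ the **child** of $(X,Y)$.

**(2.1) Algorithm for sampling a matching.**

**Input:** A weighted graph $G$, a number $H\ge\max\{n,\sum_e a_e\}$, and $\epsilon$.

**Output:** A matching of $G$.

**Algorithm:** Let
$$\ell=\lceil\delta^{-1}\ln H\rceil,\qquad T=\lceil\log_2(80^\ell H\epsilon^{-2})\rceil,\qquad \lambda_j=(1-\delta)^{\ell-j}.$$
Define random matchings $M(j,t)$, for $0\le j\le\ell$ and $0\le t\le T$, as follows.

- $M(0,t)$: select each edge independently with probability $\lambda_0a_e/(1+\lambda_0a_e)$. Make $4T$ such attempts and return the first that is a matching, or $\emptyset$ if there is none.
- $M(j,0)=\emptyset$ for $j\ge1$.
- For $j,t\ge1$, $M(j,t)$ is the child of $(X,Y)$, where $X$ and $Y$ are fresh independent copies of $M(j,t-1)$ and $M(j-1,t-1)$.

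Output $M(\ell,T)$.

**(2.2) Theorem.**

(2.2.1) *The output of Algorithm 2.1 is within distance $\epsilon$ of $\pi_1$.*

(2.2.2) *The algorithm runs in time $O(\ln n\cdot\ln(H/\epsilon))$ on $(H/\epsilon)^{O(1)}$ processors.*

(2.2.3) *Within the same bounds, one can approximate $Z(G)$ within relative error $\epsilon$ with probability at least $0.9$.*

The time depends only logarithmically on the weights. This is what lets us reach perfect matchings. Our main results are the following two theorems.

**(2.3) Theorem.** *Let $A$ be any non-negative rational $n\times n$ matrix, of bit size $N$. In time*
$$\sqrt n\,\ln^{O(1)}(N/\epsilon)$$
*on $(N/\epsilon)^{O(1)}$ processors, one can approximate $\operatorname{per}A$ within relative error $\epsilon$ with probability at least $3/4$. If $\operatorname{per}A>0$, then within the same bounds one can sample a random perfect matching of $A$, up to distance $\epsilon$.*

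**(2.4) Theorem.** *Let $G$ be a graph, not necessarily bipartite, with weights at most $1$ and $\operatorname{pm}G>0$. Let a bound $\kappa\ge\max\{1,\kappa(G)\}$ be given. In time*
$$O\big(\ln n\cdot\ln(n\kappa/\epsilon)\big)$$
*on $(n\kappa/\epsilon)^{O(1)}$ processors, one can approximate $\operatorname{pm}G$ within relative error $\epsilon$ with probability at least $3/4$, and sample a random perfect matching up to distance $\epsilon$.*

For example, a 0-1 matrix with at least $n/2$ ones in every row and column has $\kappa\le n^2$ [14]. Approximating its permanent is therefore in RNC.

**(2.5) Relation to earlier work.** Switching components of a pair of matchings is classical [12]. Rabinovich, Sinclair and Wigderson [22] studied it as a recombination rule for populations of matchings. Caputo and Sinclair [5] proved decay of entropy for other recombination models. Exchanging alternating cycles between copies with nearby weights is also an ingredient of [21]. The new point here is Theorem 3.3, which says that a single crossing contracts relative entropy by an absolute constant, for all graphs and all weights. Lemma 3.4, used in its proof, is a variant of Fefferman's inequality for martingales (see [9]).

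In Section 4 we scale rows and columns according to the probabilities that they are free, as do Dong and Jain [8]. Inequality (4.2.1) appears there and goes back to [12]. A version of (4.2.3) is in [15]. The decay estimate in Lemma 4.4 follows the pattern of Simon's inequality [23]. The exponent $1/2$ comes from the balance between two phases that is familiar from [13] and [10].

**(2.6) What remains open.** We do not obtain polylogarithmic time for all matrices. The factor $\sqrt n$ in Theorem 2.3 is spent only on finding $2n$ scaling factors. Once they are known, each further sample or estimate takes time $O(\ln n\cdot\ln(n/\epsilon))$. The number of processors is a polynomial of very large degree, and we have not tried to optimize it. We know of no analogue of crossing for mixed discriminants.

## 3. CROSSING AND RELATIVE ENTROPY

**(3.1) Notation.** Let $\mathbf K(\nu\|\pi)=\sum\nu\ln(\nu/\pi)$ denote relative entropy. For $x,y>0$, let
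$$\phi(x,y)=x\ln(x/y)-x+y.$$
The function $\phi$ is jointly convex, and $\phi(x,y)\ge(\sqrt x-\sqrt y)^2$. Throughout this section, $\lambda>0$ is fixed and
$$\pi=\pi_\lambda,\qquad \pi'=\pi_{(1-\delta)\lambda}.$$
A *colored component* $\omega$ is a component together with the division of its edges between the first and the second matching. We write $\bar\omega$ for the result of switching it.

**(3.2) Lemma.** *If $(X,Y)$ has distribution $\pi\times\pi'$, then $(X^*,Y^*)$ has distribution $\pi'\times\pi$. Given $(X^*,Y^*)$, the pair $(X,Y)$ is obtained by switching, independently with probability $\delta$, each component that has more edges in $Y^*$ than in $X^*$.*

*Proof.* Condition on the multigraph $X+Y$, which has the same distribution under $\pi\times\pi'$ and $\pi'\times\pi$. Under either measure, its components are colored independently. A component with equally many edges in the two matchings is colored uniformly under both measures, and crossing leaves it alone.

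Now let $\omega$ be augmenting. The odds of $\omega$ to $\bar\omega$ are $1:(1-\delta)$ under $\pi\times\pi'$, and $(1-\delta):1$ under $\pi'\times\pi$. Crossing moves weight $\delta$ from $\omega$ to $\bar\omega$. This turns the first odds into the second, and the moved weight is a fraction $\delta$ of the new weight of $\bar\omega$. $\square$

The main result of this section describes what happens when the parents have the wrong distributions.

**(3.3) Theorem.** *Let $X$ and $Y$ be independent random matchings with arbitrary distributions $\nu$ and $\nu'$. Let $\nu^*$ be the distribution of their child. Then*
$$\mathbf K(\nu^*\|\pi)\ \le\ \tfrac14\,\mathbf K(\nu\|\pi)+20\,\mathbf K(\nu'\|\pi').$$

We begin with a lemma on martingales. A distribution on the leaves of a finite rooted tree defines a random walk that starts at the root, descends to a leaf and stays there.

**(3.4) Lemma.** *Let $P$ and $Q$ be positive distributions on the leaves. Let $p_t$ be a function of the node at time $t$ that is a martingale under $P$, with $|p_t-1|\le\eta\le1$. Let*
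$$\mu_t=\mathbf E_Q(p_{t+1}-p_t\mid\text{node at time }t),\qquad V=\sum_t|\mu_t|.$$
*Then $\mathbf E_Q\min\{V,V^2\}\le40\,\eta\,\mathbf K(Q\|P)$.*

*Proof.* Write $K=\mathbf K(Q\|P)$ and $\Delta_t=p_{t+1}-p_t$. At the node reached at time $t$, let $P_x$ and $Q_x$ be the probabilities of stepping to $x$, and put
$$h_t^2=\sum_x\big(\sqrt{Q_x}-\sqrt{P_x}\big)^2,\qquad \sigma_t^2=\sum_xQ_x\Delta_t(x)^2.$$
By the chain rule for relative entropy, $\mathbf E_Q\sum_t h_t^2\le K$. We have $\mu_t=\sum_x(Q_x-P_x)\Delta_t(x)$ and
$$Q_x-P_x=2\sqrt{Q_x}\big(\sqrt{Q_x}-\sqrt{P_x}\big)-\big(\sqrt{Q_x}-\sqrt{P_x}\big)^2.$$
Therefore
$$|\mu_t|\le2h_t\sigma_t+2\eta h_t^2.\tag{3.4.1}$$

Let $m_t=\min\{1,\sum_{s\le t}|\mu_s|\}$. This sequence is non-decreasing, and $m_t$ is known at time $t$. Let $J=\mathbf E_Q\sum_tm_t|\mu_t|$. Since
$$\sum_tm_t|\mu_t|\ \ge\ \int_0^V\min\{1,x\}\,dx\ \ge\ \tfrac12\min\{V,V^2\},$$
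we have
$$\mathbf E_Q\,m_\infty^2\le\mathbf E_Q\min\{V,V^2\}\le2J.\tag{3.4.2}$$

Put $z_t=p_t-1$, so that $\Delta_t^2=z_{t+1}^2-z_t^2-2z_t\Delta_t$. Summation by parts, with $m_{-1}=0$, gives
$$\sum_tm_t^2(z_{t+1}^2-z_t^2)=\sum_s(m_s^2-m_{s-1}^2)(z_\infty^2-z_s^2)\le\eta^2m_\infty^2.$$
Consequently $\mathbf E_Q\sum_tm_t^2\sigma_t^2\le2\eta^2J+2\eta J\le4\eta J$. By (3.4.1) and the Cauchy–Schwarz inequality,
$$J\le2\sqrt{K\cdot4\eta J}+2\eta K\le\tfrac12J+10\eta K.$$
Thus $J\le20\eta K$, and (3.4.2) finishes the proof. $\square$

**(3.5) Exploring one component.** Suppose that $\nu$ and $\nu'$ are positive on all matchings, and order the vertices. To *visit* a vertex is to make two steps. In a step *of the first kind* we ask for its partner in the first matching, and in a step *of the second kind* for its partner in the second. The answer may be "free". We visit the least vertex, and then keep visiting the least vertex that has been named but not yet visited. The possible sequences of answers form a tree. Its leaves are the colored components containing the least vertex.

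Let $P$, $\bar P$ and $Q$ be the distributions of the leaf under $\pi\times\pi'$, $\pi'\times\pi$ and $\nu\times\nu'$. Then $\bar P(\omega)=P(\bar\omega)$. By the proof of Lemma 3.2,
$$1-\delta\le\bar P/P\le(1-\delta)^{-1}.\tag{3.5.1}$$

Let $r_t$ be the conditional $Q$-probability of the step made from the node at time $t$, divided by its conditional $P$-probability. Let $g$ and $g'$ be the products of the $r_t$ over the steps of the first and of the second kind. Then $f=Q/P=gg'$. Put
$$K_1=\mathbf E_Q\ln g,\qquad K_2=\mathbf E_Q\ln g',\qquad K=K_1+K_2=\mathbf K(Q\|P).$$

If $\omega$ has distribution $Q$, then after crossing it has distribution $F\bar P$, where
$$F(\omega)=\begin{cases}(1-\delta)f(\omega)+\delta f(\bar\omega)&\text{if }\bar\omega\text{ is augmenting},\\ f(\omega)&\text{otherwise.}\end{cases}\tag{3.5.2}$$
This follows from the description of the reverse step in Lemma 3.2.

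The next lemma says that $F$ is close to a density that can be blamed entirely on the first matching, the one we discard.

**(3.6) Lemma.** *There is a positive function $b$ on the leaves with the following properties.*

(3.6.1) *If the second matching is fixed arbitrarily and the first is drawn from $\pi'$, then $b$ has expectation $1$.*

(3.6.2) $\mathbf E_{\bar P}\big(F\ln(F/b)\big)\le\frac14K_1+20K_2$.

*Proof.* Let $p_t$ be the ratio of the $\bar P$-probability to the $P$-probability of the node at time $t$. It is a martingale under $P$, and $|p_t-1|\le2\delta$ by (3.5.1). With $\mu_t$ and $V$ as in Lemma 3.4, we get
$$\mathbf E_Q\min\{V,V^2\}\le80\,\delta K.\tag{3.6.3}$$
Let
$$c_t=\mathbf E_{\bar P}(r_t\mid\text{node at time }t)=1+\mu_t/p_t.$$
Since $|\mu_t|\le4\delta$, we have $|\ln c_t|\le2|\mu_t|$. Define
$$\beta=\prod_{t\text{ of the first kind}}\frac{r_t}{c_t},\qquad b=(1-\delta)\beta+\delta.$$
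Thus $\beta=ge^{-L}$ with $|L|\le2V$.

Suppose that the second matching is fixed and the first is drawn from $\pi'$. Each step of the first kind is then distributed according to $\pi'$ conditioned on the earlier answers of the first kind, exactly as under $\bar P$. So each factor $r_t/c_t$ has conditional expectation $1$, which proves (3.6.1).

Next we bound $\mathbf E_{\bar P}\,\phi(f,\beta)$. We use the identities
$$\phi(f,ge^{\mp L})=\phi(f,g)\pm fL+g(e^{\mp L}-1).$$
Where $V\le1$, we add the two identities and use $\phi\ge0$ to get
$$\phi(f,\beta)\le2\phi(f,g)+2g(\cosh L-1)\le2\phi(f,g)+6gV^2.$$
Where $V>1$, the first identity gives
$$\phi(f,\beta)\le\phi(f,g)+2fV+\beta.$$

To handle the last term, let $\tau$ be the first time $t$ with $\sum_{s\le t}|\mu_s|>1$. This is a stopping time, finite exactly when $V>1$. Let $\beta_t$ and $g_t$ be the partial products over the steps $s<t$. They are martingales under $\bar P$ and $P$ respectively, and $\beta_\tau\le e^2g_\tau$. Hence
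$$\mathbf E_{\bar P}(\beta;\,V>1)=\mathbf E_{\bar P}(\beta_\tau;\,V>1)\le8\,\mathbf E_P(g_\tau;\,V>1)=8\,\mathbf E_P(g;\,V>1).$$

We have $\mathbf E_P\,\phi(f,g)=K_2$. Collecting the terms and using (3.5.1), we obtain
$$\mathbf E_{\bar P}\,\phi(f,\beta)\le3K_2+3\,\mathbf E_Q(V;\,V>1)+8\,\mathbf E_P\big(g\min\{1,V^2\}\big).$$
Moreover $g\le2f+2(\sqrt f-\sqrt g)^2\le2f+2\phi(f,g)$. So, by (3.6.3),
$$\mathbf E_{\bar P}\,\phi(f,\beta)\le19K_2+19\,\mathbf E_Q\min\{V,V^2\}\le19K_2+1520\,\delta K.$$

Finally, by (3.5.2), $F(\omega)=(1-\delta)f(\omega)+\delta x$, where $x$ is $f(\omega)$ or $f(\bar\omega)$. By convexity,
$$\phi\big(F(\omega),b(\omega)\big)\le\phi\big(f(\omega),\beta(\omega)\big)+\delta\,\phi\big(f(\omega),1\big)+\delta\,\phi\big(f(\bar\omega),1\big).$$
Since $\mathbf E_P\,\phi(f,1)=K$, the last two terms together have $\bar P$-expectation at most $3\delta K$. Both $F$ and $b$ have $\bar P$-expectation $1$, so
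$$\mathbf E_{\bar P}\big(F\ln(F/b)\big)=\mathbf E_{\bar P}\,\phi(F,b)\le19K_2+1523\,\delta K\le\tfrac14K_1+20K_2.\qquad\square$$

**(3.7) Proof of Theorem 3.3.** By continuity, we may assume that $\nu$ and $\nu'$ are positive. Then so is $\nu^*$. Let $\omega_1,\omega_2,\dots$ be the colored components of $(X,Y)$ in the order of their least vertices. Let $\omega_1^*,\omega_2^*,\dots$ be those of $(X^*,Y^*)$.

Fix $\omega_1,\dots,\omega_{i-1}$, and let $U$ be the set of the remaining vertices. Conditionally, the restrictions of $X$ and $Y$ to $U$ are still independent. The same conditioning turns $\pi$ and $\pi'$ into the corresponding measures of the graph induced on $U$. So Section 3.5 and Lemma 3.6 apply to that graph. They give functions $g_i,g_i',f_i,F_i,b_i$, which depend on $\omega_1,\dots,\omega_{i-1}$.

The conditional probability of an answer about $X$ depends only on the earlier answers about $X$, and similarly for $Y$. Every vertex is eventually visited. Hence
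$$\prod_ig_i(\omega_i)=\frac{\nu(X)}{\pi(X)},\qquad\prod_ig_i'(\omega_i)=\frac{\nu'(Y)}{\pi'(Y)}.\tag{3.7.1}$$

Let $\mathbf E$ denote expectation when $(X,Y)$ is drawn from $\nu\times\nu'$, and $\mathbf E_0$ when it is drawn from $\pi\times\pi'$. We claim that
$$\mathbf E_0\Big(\prod_i\frac{b_i(\omega_i^*)\,f_i(\omega_i)}{F_i(\omega_i^*)}\ \Big|\ Y^*\Big)=1.\tag{3.7.2}$$
Indeed, by Lemma 3.2, given $Y^*$ we may draw $X^*$ from $\pi'$ and then obtain each $\omega_i$ from $\omega_i^*$ by a fresh coin. Reveal the components in the order $\omega_1^*,\omega_1,\omega_2^*,\omega_2,\dots$. Before $\omega_i^*$ is revealed, the restriction of $X^*$ to $U$ has the distribution $\pi'$ of the graph induced on $U$. So $b_i(\omega_i^*)$ has conditional expectation $1$, by (3.6.1). After $\omega_i^*$ is revealed, $f_i(\omega_i)$ has conditional expectation $F_i(\omega_i^*)$, by (3.5.2). This proves (3.7.2).

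Multiply (3.7.2) by $\nu^*(Y^*)/\pi(Y^*)$, which has $\mathbf E_0$-expectation $1$, and average. By (3.7.1), the factor $\prod_if_i(\omega_i)$ converts $\mathbf E_0$ into $\mathbf E$. Thus
$$\mathbf E\Big(\frac{\nu^*(Y^*)}{\pi(Y^*)}\prod_i\frac{b_i(\omega_i^*)}{F_i(\omega_i^*)}\Big)=1.$$
We apply Jensen's inequality, and then (3.6.2) conditionally on $\omega_1,\dots,\omega_{i-1}$:
$$\mathbf K(\nu^*\|\pi)\le\mathbf E\sum_i\ln\frac{F_i(\omega_i^*)}{b_i(\omega_i^*)}\le\mathbf E\sum_i\Big(\tfrac14\ln g_i(\omega_i)+20\ln g_i'(\omega_i)\Big).$$
By (3.7.1), the right side equals $\frac14\mathbf K(\nu\|\pi)+20\,\mathbf K(\nu'\|\pi')$. $\square$

## 4. SCALING A MATRIX

**(4.1) Notation.** In this section $n$ exceeds a large absolute constant. All matrices are non-negative and square, of order at most $n$, with positive permanent. A *line* is a row or a column. A *scaling* multiplies each line by a positive number. It does not change the distribution of a random perfect matching.

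For a matrix $B$, let $\rho_v$ be the probability under $\pi_1$ that the line $v$ is free. Put
$$k(B)=\sum_v\rho_v,\qquad \Gamma(B)=\ln\frac{Z(B)}{\operatorname{per}B}\ge0,\qquad w_{uv}=\frac{\operatorname{per}(B-u-v)}{\operatorname{per}B},$$
where $B-u-v$ is $B$ without row $u$ and column $v$. Thus $\kappa(B)=\sum w_{uv}\le e^{\Gamma(B)}-1$.

We call $B$ **balanced** if its entries are at most $n^5$ and $\Gamma(B)\le1$. Our aim is to find a balanced scaling.

Suppose that the entries of $B$ are at most $n^{O(1)}$. By Theorem 2.2, whose proof does not use this section, polynomially many parallel samples estimate the $\pi_1$-probabilities of polynomially many events within any prescribed error $n^{-O(1)}$. We assume here that all such estimates are accurate, and account for failures in Section 5.3.

**(4.2) Lemma.**

(4.2.1) *For every row $u$ and column $v$, we have $b_{uv}\rho_u\rho_v\le1$.*

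(4.2.2) *If every line is multiplied by a factor in $[1/4,4]$, then each $\rho_v$ changes by a factor of at most $16$.*

(4.2.3) *For all rows $r,u$ and columns $c,v$, we have $w_{rv}\,b_{rc}\,w_{uc}\le w_{uv}$.*

*Proof.* Let $I_v$ be the indicator that $v$ is free. Draw $X$ and $Y$ independently from $\pi_1$, and put $\xi_v=I_v(X)-I_v(Y)$. Then $\xi_v\ne0$ exactly when $v$ is an end of a path of $X+Y$. Switching the component of $v$ preserves the distribution of the pair. So
$$\operatorname{Cov}(I_v,I_z)=\tfrac12\mathbf E(\xi_v\xi_z)=\tfrac12\mathbf E(\xi_v\xi_z;\ v\text{ and }z\text{ lie in one component}).$$
It follows that $\sum_z|\operatorname{Cov}(I_v,I_z)|\le\mathbf P(\xi_v\ne0)\le2\rho_v$.

A path joining a row $u$ to a column $v$ has odd length, so $\xi_u=\xi_v$. Hence $\operatorname{Cov}(I_u,I_v)\ge0$, and
$$1\ge\pi_1\{uv\in M\}=b_{uv}\,\mathbf E(I_uI_v)\ge b_{uv}\rho_u\rho_v.$$
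This is (4.2.1).

If each line $z$ is multiplied by $e^{sy_z}$, then
$$\frac{d\Gamma}{ds}=-\sum_zy_z\rho_z,\qquad\frac{d\rho_v}{ds}=-\sum_zy_z\operatorname{Cov}(I_v,I_z).\tag{4.2.4}$$
So $|d\ln\rho_v/ds|\le2\max_z|y_z|$, which gives (4.2.2).

For (4.2.3), multiply both sides by $(\operatorname{per}B)^2$. Each side becomes a sum over bipartite multigraphs in which $u$ and $v$ have degree $1$ and all other lines have degree $2$. Suppose that such a multigraph has $q$ cycles of length at least $4$. It occurs $2^q$ times on the right. It occurs at most $2^q$ times on the left, since after the edge $rc$ is removed, the coloring of every path is forced by its ends. $\square$

A **round** is the following operation. Estimate every $\rho_v$ within $n^{-2}/2$. Call $v$ *heavy* if the estimate is at least $n^{-2}$, and *light* otherwise. Multiply the heavy lines by $2$ and divide the light lines by $4$.

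**(4.3) Lemma.** *Let $B$ have entries at most $n^{12}$, and let $x\ge1$. In $O(\ln n+\Gamma(B)/x)$ rounds one can find a scaling $B'$ with entries at most $n^5$ and $k(B')\le1.1x$. For $x=1$, this scaling is balanced.*

*Proof.* By (4.2.1), an entry whose row and column are both heavy is at most $16n^4\le n^5$ after the round. Every other entry is at least halved. So after $O(\ln n)$ rounds all entries are at most $n^5$, and they remain so.

The sum of $\rho_v$ over the light lines is at most $4/n$. By (4.2.2) and (4.2.4), a round changes $\Gamma$ by at most
$$-\frac{\ln2}{16}\Big(k-\frac4n\Big)+16\ln4\cdot\frac4n\ \le\ -\frac k{24}+\frac{90}n.$$
In particular, the first $O(\ln n)$ rounds increase $\Gamma$ by at most $1$. After them, we stop as soon as the sum of the estimates is at most $x$. This sum is within $1/n$ of $k$. Hence every further round decreases $\Gamma$ by at least $x/30$, and the bound follows from $\Gamma\ge0$.

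If $k\le1.1$, a matching drawn from $\pi_1$ is perfect with probability at least $1-k/2>1/e$. So $\Gamma\le1$. $\square$

A round changes each line by a bounded factor, whereas exponentially large factors may be needed. The next lemma finds such factors quickly when only one row and one column are missing.

Let $C$ be a positive matrix with a distinguished row $s$ and column $t$, and let $B=C-s-t$. We denote the entries of both matrices by $b_{uv}$. Call $C$ *admissible* if $B$ is balanced and all entries of $C$ are at most $n^5$. Define $R(C)$ by
$$e^{-R(C)}=\frac{\operatorname{per}C}{\operatorname{per}B}=b_{st}+\sum_{u,v}b_{sv}\,w_{uv}\,b_{ut},$$
where $w_{uv}$ refers to $B$. Scaling a line other than $s$ and $t$ does not change $R$.

**(4.4) Lemma.** *Let $C$ be admissible. With $O(\ln n)$ rounds and polylogarithmic additional time, one can find an admissible scaling $C'$ such that*
$$R(C')\le\tfrac{12}{13}R(C)+O(\ln n).$$

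*Proof.* We build a directed graph on the lines of $C$.

- From each row $u$ to each column $v$, draw an arc of weight $b_{uv}$. Its length is the least integer $j\ge1$ with $b_{uv}\ge n^{-12j}$.
- For each row $u$ and column $v$ of $B$, estimate $w_{uv}$ within $n^{-12}/3$. If the estimate is at least $\frac23n^{-12}$, draw an arc from $v$ to $u$, of weight $w_{uv}$ and length $1$.

These estimates are available because $w_{uv}$ is the probability that exactly $u$ and $v$ are free, divided by the probability, at least $1/e$, that no line is free. An arc of length $j$ has weight at least $n^{-13j}$. If there is no arc from $v$ to $u$, then $w_{uv}<n^{-12}$.

Call a perfect matching of $B$ *typical* if for each of its edges $uv$ there is an arc from $v$ to $u$. A random perfect matching contains $uv$ with probability $b_{uv}w_{uv}$. So it is typical with probability at least $1-n^{2+5-12}\ge1/2$. In particular, every line can be reached from $s$.

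Let $\psi_z$ be the distance from $s$ to $z$. These distances are computed in polylogarithmic time by repeated min-plus squaring. By (4.2.3), the product of the weights along any path from $s$ to $t$ is at most $e^{-R(C)}$. Hence
$$R(C)\le13\,\psi_t\ln n.$$

Multiply each row $u$ by $n^{-\psi_u}$ and each column $v$ by $n^{\psi_v}$. This lowers $R$ by $\psi_t\ln n\ge R(C)/13$. The new quantities are
$$\tilde b_{uv}=b_{uv}\,n^{\psi_v-\psi_u},\qquad\tilde w_{uv}=w_{uv}\,n^{\psi_u-\psi_v}.$$
If the arc from $u$ to $v$ has length $j$, then $\psi_v-\psi_u\le j$, and $b_{uv}<n^{-12(j-1)}$ when $j\ge2$. So all $\tilde b_{uv}\le n^6$. We claim that
$$\tilde w_{uv}\le2n^3\quad\text{for all }u,v.\tag{4.4.1}$$

Since $w_{uv}\le2$, this is clear when $\psi_u\le\psi_v+3$. Suppose that $\psi_u>\psi_v+3$. Let $M$ be a matching of $B$ in which exactly $u$ and $v$ are free, and let $M'$ be a typical perfect matching. Then $M+M'$ contains a path
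$$v=c_0,\ r_1,\ c_1,\ \dots,\ c_{q-1},\ r_q=u,\qquad r_ic_{i-1}\in M',\quad r_ic_i\in M.$$
As $M'$ is typical, $\psi_{r_i}\le\psi_{c_{i-1}}+1$. So there is a first index $i$ with $\psi_{c_i}\ge\psi_v+3$. Write $r=r_i$ and $c=c_i$. Then $\psi_r\le\psi_v+3$. Let $j$ be the length of the arc from $r$ to $c$, so that $\psi_c-\psi_v\le3+j$. We check that
$$\tilde w_{rv}\tilde b_{rc}=w_{rv}\,b_{rc}\,n^{\psi_c-\psi_v}\le n^{-3}.\tag{4.4.2}$$
If $j\ge2$, the product is at most $2n^{3+j-12(j-1)}\le2n^{-7}$. If $j=1$, then $\psi_r\ge\psi_v+2$. So there is no arc from $v$ to $r$, and the product is at most $n^{-12+5+4}$.

Delete $rc$ from $M$ and switch the part of the path from $c$ to $u$. We obtain one matching with free lines $r,v$ and one with free lines $u,c$. For given $r$ and $c$, this map is injective. Summing the scaled weights over $M$ and $M'$, we get
$$\tfrac12\tilde w_{uv}\le\sum_{(r,c)\text{ satisfying (4.4.2)}}\tilde w_{rv}\,\tilde b_{rc}\,\tilde w_{uc}\le\frac1n\max\tilde w.$$
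So the maximum of $\tilde w$ is not attained at a pair with $\psi_u>\psi_v+3$. This proves (4.4.1).

Now multiply all rows other than $s$ by $2n^5$. Then the scaled $B$ has $\kappa\le1$, so $\Gamma\le1$ by (1.2.1), and its entries are at most $n^{12}$. Lemma 4.3 balances it in $O(\ln n)$ rounds, multiplying each line by at most $n^{O(1)}$. Finally, divide $s$ and $t$ by $n^{O(1)}$ so that their entries are at most $n^5$. This raises $R$ by $O(\ln n)$. $\square$

## 5. PROOF OF THE MAIN RESULTS

**(5.1) Proof of Theorem 2.2.** The algorithm evaluates a binary tree of height at most $T=O(\ln(H/\epsilon))$. A crossing takes time $O(\ln n)$ by pointer jumping, since $X+Y$ has degrees at most $2$. This gives (2.2.2).

We have $\lambda_0H\le1$. So an attempt in $M(0,t)$ selects no edge with probability at least $1/e$. Conditioned on being a matching, an attempt has distribution $\pi_{\lambda_0}$. The probability that all attempts fail at some leaf is at most $2^T(1-1/e)^{4T}\le2^{-T}\le\epsilon/80$. At this cost, we may assume that $M(0,t)$ has distribution exactly $\pi_{\lambda_0}$.

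Let $K_{j,t}$ be the relative entropy of the distribution of $M(j,t)$ with respect to $\pi_{\lambda_j}$. Then $K_{0,t}=0$. For $j\ge1$, we have $K_{j,0}=\ln Z_{\lambda_j}\le\sum_ea_e\le H$. By Theorem 3.3,
$$K_{j,t}\le\tfrac14K_{j,t-1}+20K_{j-1,t-1}.$$
Induction on $t$ gives $K_{j,t}\le80^j\,2^{-t}H$. Hence $K_{\ell,T}\le\epsilon^2$. By Pinsker's inequality the distance to $\pi_1$ is at most $\epsilon/\sqrt2$, and (2.2.1) follows.

For (2.2.3), let $x_i=(1+1/n)^{-i}$, and let $q=O(n\ln(H/\epsilon))$ be least with $x_qH\le\epsilon/4$. Then $1\le Z_{x_q}\le e^{\epsilon/4}$. Each ratio $Z_{x_{i+1}}/Z_{x_i}$ is the expectation under $\pi_{x_i}$ of $(1+1/n)^{-|M|}\in[1/e,1]$. We estimate all $q$ ratios simultaneously within $\epsilon/(20q)$, by averaging polynomially many sufficiently accurate samples. The reciprocal of the product of the estimates approximates $Z$ as required. $\square$

**(5.2) Proof of Theorem 2.4.** Multiply all weights by $\kappa$ and apply Theorem 2.2 with $H=2n^2\kappa$. By (1.2.1), a matching drawn from $\pi_\kappa$ is perfect with probability $p\ge1/e$. We estimate $p$ and $Z_\kappa$, and use $\operatorname{pm}G=\kappa^{-n}pZ_\kappa$. To sample, we draw $O(\ln(2/\epsilon))$ sufficiently accurate samples in parallel and return the first perfect one. $\square$

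**(5.3) Proof of Theorem 2.3.** Matrices of bounded order are handled by enumeration, so let $n$ be large. We may assume that $\epsilon\le1/10$. It suffices to find a balanced scaling. Indeed, for a balanced matrix we can take $H=n^7$, and a matching drawn from $\pi_1$ is perfect with probability at least $1/e$. We then finish as in Section 5.2.

*Step 1: an initial scaling.* Give each non-zero entry the integer weight $\lceil\log_2a_{uv}\rceil$, of absolute value $O(N)$. For polynomially bounded integer weights, a perfect matching of maximum weight can be found in RNC [20]. If no perfect matching is found, output $0$. Otherwise a shortest path computation gives dual integers with $y_u+y_v\ge\lceil\log_2a_{uv}\rceil$, with equality on the matching. Divide each line $z$ by $2^{y_z}$. Now all entries are at most $1$, and the permanent is at least $2^{-n}$.

Raise every entry smaller than $\theta=\epsilon\,2^{-n}/(10\,n!)$ to $\theta$. This changes the permanent by a factor of at most $1+\epsilon/10$, and the distribution of a random perfect matching by at most $\epsilon/10$. From now on, $A$ denotes the resulting matrix. Its entries lie in $[\theta,1]$. Since $Z(A)\le(n+1)^n$, we have $\Gamma(A)=O(n\ln n)$.

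*Step 2: balancing all but $3\sqrt n$ lines.* Apply Lemma 4.3 with $x=\sqrt n$. After $O(\sqrt n\ln n)$ rounds we have a scaling $A'$ with $k(A')\le1.1\sqrt n$. By Markov's inequality, a matching drawn from $\pi_1$ has at most $3\sqrt n$ free lines with probability at least $1/2$. Draw $O(\ln(1/\epsilon))$ matchings, and let $S$ be the set of free lines of the first one with this property.

There are at most $(2n+1)^{3\sqrt n}$ possible sets $S$. So, except with probability $\epsilon/10$, the set we obtain satisfies
$$\frac{\operatorname{per}(A'-S)}{Z(A')}=\pi_1\{\text{the set of free lines is }S\}\ge\frac{\epsilon}{20}(2n+1)^{-3\sqrt n}.$$
Since $Z(A'-S)\le Z(A')$, we get $\Gamma(A'-S)=O(\sqrt n\ln n+\ln(1/\epsilon))$. Lemma 4.3 with $x=1$ balances $A'-S$ in $O(\sqrt n\ln n+\ln(1/\epsilon))$ rounds.

*Step 3: restoring the remaining lines.* The set $S$ contains equally many rows and columns. We restore them one pair $s,t$ at a time. Let $B$ be the current balanced matrix, and let $C$ be $B$ with row $s$ and column $t$ adjoined.

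Scale row $s$ so that its largest entry outside column $t$ is $b_{sv}=1$. Then scale column $t$ so that its largest entry is $b_{ut}=1$. Now $C$ is admissible. Either $u=s$ and $b_{st}=1$, or
$$\frac{b_{st}\,b_{uv}}{b_{sv}\,b_{ut}}=\frac{a_{st}\,a_{uv}}{a_{sv}\,a_{ut}}\ge\theta^2.$$
In both cases
$$R(C)\le-\ln b_{st}\le\ln(n^5/\theta^2)=O(n\ln n+\ln(1/\epsilon)).$$
After $O(\ln(n/\epsilon))$ applications of Lemma 4.4 we have $R(C)=O(\ln n)$. Since $Z(C)\le(1+n^6)^2Z(B)$, it follows that $\Gamma(C)=O(\ln n)$. Lemma 4.3 then balances $C$ in $O(\ln n)$ rounds.

Thus each of the at most $\frac32\sqrt n$ pairs costs polylogarithmic time, and at the end we have a balanced scaling of $A$.

Altogether we make $\sqrt n\ln^{O(1)}(n/\epsilon)$ successive batches of estimates. Each batch takes polylogarithmic time by Theorem 2.2. By Hoeffding's inequality, with polynomially many sufficiently accurate samples, the total probability that any estimate or subroutine fails is at most $\epsilon/10$. We abort if a loop exceeds its stated bound. $\square$

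## 6. REMARKS

**(6.1) The binary model.** All numbers in our algorithms are rational, and their bit sizes remain polynomial. This needs checking only for the distances $\psi_z$ in Lemma 4.4. An admissible matrix $C$ has entries at most $n^5$ and permanent at least $e^{-R(C)-1}$. So each line contains an entry at least $e^{-R(C)-1}n^{-6n}$. The cross-ratio bound used in Step 3 then shows that every entry has polynomially bounded logarithm. Hence the $\psi_z$ are polynomially bounded.

Arithmetic on such numbers, including iterated sums and products, is in NC. Each biased coin can be simulated, with a sufficiently small inverse polynomial error, by logarithmically many fair bits. So the theorems hold for Boolean circuits of polynomial size, with an extra polylogarithmic factor in the depth.

**(6.2) Applications to counting.** Theorem 2.4 puts approximate counting and sampling of perfect matchings in RNC for every class of graphs with polynomially bounded $\kappa$. Besides dense bipartite graphs, this covers graphs on $2n$ vertices with minimum degree at least $n$ [14]. It also covers lattices with periodic boundary conditions in any dimension [16], and so the three-dimensional dimer model.

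**(6.2.1) Example. Planar bipartite graphs.** *A random perfect matching of a weighted planar bipartite graph can be sampled, up to distance $\epsilon$, in time $\ln^{O(1)}(N/\epsilon)$ on $(N/\epsilon)^{O(1)}$ processors, where $N$ is the size of the input.* This includes domino and lozenge tilings of arbitrary regions, for which $\kappa$ may be exponentially large.

The weighted number of perfect matchings of a planar graph is computable in NC (see [25]). Hence so are all the $w_{uv}$. Delete the edges that lie in no perfect matching, and treat each connected component $B$ separately. In such a component all $w_{uv}$ are positive ([18], Theorem 4.1.1).

We now use the one-sided rescaling of [6]. Fix a column $v$. Multiply each row $r$ by $w_{rv}$, and then divide each column by its largest entry. The new entries are at most $1$. By (4.2.3), the new ratios are
$$\tilde w_{uc}=\frac{\max_r w_{rv}\,b_{rc}\,w_{uc}}{w_{uv}}\le1.$$
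So $\kappa\le n^2$, and Theorem 2.4 applies. The same argument turns NC counting into RNC sampling for every class of weighted bipartite graphs that is closed under taking subgraphs.
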